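# Mixing rates without loss for time-changes of unipotent flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ravotti proved that if a unipotent flow mixes at rate $t^{-\beta}$, then its admissible time-changes mix polynomially. His proof gives an exponent below $\min(\beta,1)/8$. We obtain the exponent $\beta$ itself when $\beta<1$. In general we obtain every exponent below $\min(\beta,\kappa)$, where $\kappa\in\{1,\frac32,2\}$ depends only on the Jordan form of the generator of the flow. On compact quotients we prove an asymptotic formula, which shows that the optimal exponent does not depend on the time-change when it is less than $\kappa$. The main tool is an $L^p$ bound for unipotent ergodic averages, $p\le6$, derived from Fourier decoupling.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, $\Gamma$ a lattice, and $\mu$ the invariant probability measure on $M=\Gamma\backslash G$. Put $\rho(g)f(x)=f(xg)$. Fix a nonzero nilpotent $U\in\mathfrak g$, and write $u_s=\exp(sU)$ and $h_sx=xu_s$. By the Jacobson–Morozov theorem there are $X,V\in\mathfrak g$ with
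$$[X,U]=U,\qquad [X,V]=-V,\qquad [U,V]=2X.$$

Let $\|f\|_{p,k}$ be the sum of the $L^p$ norms of the derivatives of $f$ of order at most $k$ along a basis of $\mathfrak g$. Let $H^\infty$ be the space of functions with all $\|f\|_{2,k}$ finite. Let $\mathcal A$ be the algebra of real functions with $\|f\|_{p,k}$ finite for all $k$ and all $p<\infty$, and let $\mathcal A_0$ be its subspace of mean zero. Then $\mathcal A\supset C_c^\infty(M)$, with equality if $M$ is compact.

A *generator* is a positive $\tau\in H^\infty$ with $\mu(\tau)=1$ and with $\tau$ and $1/\tau$ bounded. As in [R1], it is *admissible* if $X\tau$ and $X^2\tau$ are also bounded. The flow $h^\tau_t$ of $\tau^{-1}U$ preserves $\mu^\tau=\tau\mu$. Put
$$C^\tau_{f,g}(t)=\int f\circ h^\tau_t\cdot g\,d\mu^\tau-\mu^\tau(f)\mu^\tau(g),\qquad C_{f,g}=C^1_{f,g},$$
$$\alpha(\tau)=\sup\{a:\ C^\tau_{f,g}(t)=O(t^{-a})\text{ for all }f,g\in\mathcal A\}.$$
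Under the strong spectral gap assumption, there are $\beta>0$ and $k_0$ such that (see [R1, Theorem 2])
$$|C_{f,g}(t)|\lesssim \|f\|_{2,k_0}\|g\|_{2,k_0}\,t^{-\beta}\qquad(f,g\in H^\infty,\ t\ge1).\tag{$\mathrm M_\beta$}$$
**We assume $(\mathrm M_\beta)$ throughout.**

### Previous results

- Ravotti [R1] proved polynomial mixing for all admissible time-changes. His proof gives the exponent $\beta/(8+8\beta)$, quoted there as $\beta/8$. He left open whether the optimal exponent depends on $\tau$.
- Kanigowski and Ravotti [KR] deduced polynomial mixing of all orders, using [R1] as the input for two-fold mixing.
- For compact quotients of $\mathrm{SL}_2(\mathbb R)$, Forni and Ulcigrai [FU] had obtained half of Ratner's optimal exponent [Rat]. Recently Ravotti [R2] obtained the full exponent in that case. When the Casimir operator has an eigenvalue in $(0,\frac14)$, he also proved asymptotics with a power saving.

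Outside compact quotients of $\mathrm{SL}_2(\mathbb R)$, I know of no improvement of the exponent in [R1].

### New results

**Theorem A.** *Let $\tau$ be admissible.*

1. *If $\beta<1$, then $C^\tau_{f,g}(t)=O(t^{-\beta})$ for all bounded $f,g\in\mathcal A$.*
2. *$\min(\alpha(\tau),1)=\min(\alpha(1),1)$.*

To go beyond the exponent $1$, define
$$\kappa=\begin{cases}2&\text{if all Jordan blocks of }\operatorname{ad}U\text{ have size 1 or 3},\\ 1&\text{if some block has size 2},\\ 3/2&\text{otherwise},\end{cases}\qquad b=\begin{cases}3\beta/2&\text{if }M\text{ is compact},\\ \beta&\text{otherwise}.\end{cases}$$
Every unipotent flow in $\mathrm{SL}_2(\mathbb R)$, $\mathrm{SL}_2(\mathbb C)$, $\mathrm{SO}(n,1)$, or a product of such groups has $\kappa=2$. Every even nilpotent element, such as a regular one in $\mathfrak{sl}_n(\mathbb R)$, has $\kappa\ge3/2$.

**Theorem B.** *Let $\tau$ be any generator and $f,g\in\mathcal A$. Put $\tilde f=\tau(f-\mu^\tau(f))$ and $\tilde g=\tau(g-\mu^\tau(g))$. For every $\varepsilon>0$,*
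$$C^\tau_{f,g}(t)=C_{\tilde f,\tilde g}(t)+O\big(t^{-\min(b,\kappa)+\varepsilon}\big).$$

**Corollary.** *Let $\tau$ be any generator.*

1. *$\alpha(\tau)\ge\min(\beta,\kappa)$.*
2. *If $M$ is compact, then $\min(\alpha(\tau),\kappa)=\min(\alpha(1),\kappa)$.*
3. *If $M$ is a compact quotient of $\mathrm{SL}_2(\mathbb R)$, then $t^j\frac{d^j}{dt^j}\big(C^\tau_{f,g}-C_{\tilde f,\tilde g}\big)$ satisfies the error bound of Theorem B for every $j\geq0$.*

For $\mathrm{SL}_2(\mathbb R)$ and $\mathrm{SL}_2(\mathbb C)$, the decay of spherical functions forces $\beta\le1$ and $\beta\le2$ respectively. So there is no loss of exponent on any hyperbolic surface or 3-manifold of finite volume.

Theorem B is new even for compact surfaces. If the Casimir operator has no eigenvalue in $(0,\frac14]$, it gives the error $t^{-3/2+\varepsilon}$, while [R2] bounds the same difference by $O(t^{-1})$. Part 3 of the Corollary gives, for smooth data, the decay rate for coboundaries conjectured in [R2]; see §7.

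I do not determine whether $\alpha(\tau)=\alpha(1)$ outside the ranges stated above.

Write $S_sf=\int_0^sf\circ h_r\,dr$ and $A_s=S_s/s$. The main input for Theorem B is the following.

**Theorem C.** *Let $2\le p\le6$. Put $\theta_p=1/2$ if $\kappa>1$, and $\theta_p=1/p$ otherwise. Put $b_p=\beta/2$ if $M$ is compact, and $b_p=\beta/p$ otherwise. For all $f\in\mathcal A_0$ and $\varepsilon>0$,*
$$\|A_tf\|_p\lesssim t^{-\min(\theta_p,b_p)+\varepsilon}\qquad(t\ge1).$$

**Sources of the methods.** Section 3 is an exact form of mixing via shearing [M, FU]. The idea of discarding a small exceptional set is from [R1]. Section 4 rests on the theorem of Bourgain and Demeter [BD], and its iteration follows ideas of Pramanik–Seeger [PS] and Gan–Guo–Wang [GGW]. The related restricted projection theorems are used in unipotent dynamics in [LMW].

Implied constants may depend on the fixed functions and exponents, but never on times or scales.

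## 2. Preliminaries

We use repeatedly that $Z\rho(g)=\rho(g)\operatorname{Ad}(g^{-1})Z$ for $Z\in\mathfrak g$. Let $\mathfrak g_j$ be the $j$-eigenspace of $\operatorname{ad}X$, and put $a_\ell=\exp(-(\log\ell)X)$. Then
$$u_sa_\ell=a_\ell u_{\ell s},\qquad \operatorname{Ad}(a_\ell^{-1})=\ell^j\ \text{ on }\mathfrak g_j.$$
For $\ell\geq1$, the Cartan decomposition gives $a_\ell=cu_sc'$ with $s=\ell^{1/2}-\ell^{-1/2}$ and $c,c'\in\exp\mathbb R(U-V)$. The last group has bounded adjoint action. Hence $(\mathrm M_\beta)$ implies
$$|\langle\rho(a_\ell)f,g\rangle|\lesssim\ell^{-\beta/2}\|f\|_{2,k_0}\|g\|_{2,k_0}\qquad(\mu(f)=0,\ \ell\ge1).\tag{2.1}$$

**Lemma 1.** *$H^\infty\cap L^\infty\subset\mathcal A$. In particular $\tau,1/\tau\in\mathcal A$ for every generator $\tau$.*

*Proof.* Put $f_x(Z)=f(x\exp Z)$ on a small fixed ball. By Sobolev embedding and invariance of $\mu$, the function $x\mapsto\|f_x\|_{C^N}$ is in $L^2(M)$ for every $N$. The interpolation inequality $\|f_x\|_{C^j}\lesssim\|f\|_\infty^{1-j/N}\|f_x\|_{C^N}^{j/N}$ puts the derivatives of order $j$ in $L^{2N/j}$. The claim for $1/\tau$ follows by the chain rule. ∎

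**Lemma 2.** *For any measure-preserving flow, if $0\le\gamma<1-1/p$ and $\|S_Lf\|_p\lesssim L^{1-\gamma}$ for all $L>0$, then*
$$\Big\|\sup_{0\le s\le t}|S_sf|\Big\|_p\lesssim t^{1-\gamma}.$$

*Proof.* Up to a null set, $[0,s]$ is a disjoint union of dyadic subintervals of $[0,t]$, at most one of each length. The maximum of the absolute values of the integrals over the $2^n$ intervals of length $2^{-n}t$ has norm $\lesssim2^{n/p}(2^{-n}t)^{1-\gamma}$. Sum over $n$. ∎

## 3. A smoothing identity and the proof of Theorem A

Fix a generator $\tau$ and $f,g\in\mathcal A$. Subtracting constants, assume that $F_1=\tau g$ and $F_2=\tau f$ lie in $\mathcal A_0$. Fix $t\ge1$ and an integer $N\ge1$, and put $\mathbf w=(X^j(\tau-1))_{0\le j\le N+1}$. On $M\times\mathbb R$ define
$$\sigma=s/t,\qquad \omega=(\omega_0,\dots,\omega_{N+1})=t^{-1}S_s\mathbf w(x),\qquad y=\sigma+\omega_0=t^{-1}S_s\tau(x).$$
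Then $h^\tau_tx=h_{s(x)}x$, where $s(x)\asymp t$ is the unique solution of $y=1$. For a kernel $Q(x,s)$ write
$$\langle Q;F_1,F_2\rangle=\frac1t\iint Q(x,s)F_1(x)F_2(h_sx)\,d\mu\,ds.$$
Since $\partial_sy=\tau(h_sx)/t$, we have $C^\tau_{f,g}(t)=\langle\delta(y-1);F_1,F_2\rangle$.

Fix a smooth $\chi(\omega_0,\omega_1)$ with values in $[0,1]$, supported in $[-\frac18,\frac18]^2$ and equal to $1$ on $[-\frac1{16},\frac1{16}]^2$. Put
$$C^\chi(t)=\langle\chi\,\delta(y-1);F_1,F_2\rangle=\int\chi|_{s=s(x)}\cdot g\cdot f\circ h^\tau_t\,d\mu^\tau,$$
and let $E_t=\{x:\chi|_{s=s(x)}\ne1\}$. By Hölder's inequality,
$$|C^\tau_{f,g}(t)-C^\chi(t)|\lesssim\mu(E_t)^{1-\varepsilon}\tag{3.1}$$
for every $\varepsilon>0$. If $f$ and $g$ are bounded, one may take $\varepsilon=0$.

**Lemma 3.** *There are functions $\Phi_{ij}(\sigma,\omega)$, independent of $\tau,t,f,g$, such that*
$$C^\chi(t)=\sum_{i+j\le N}\langle\Phi_{ij}(\sigma,\omega);X^iF_1,X^jF_2\rangle.\tag{3.2}$$
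*Each has the form $\Phi'+\mathbf 1_{y>1}(y-1)^{N-1}\Phi''$. Here $\Phi'$ and $\Phi''$ are polynomials in $\omega_2,\dots,\omega_{N+1}$ whose coefficients are $C_c^\infty$ functions of $(\sigma,\omega_0,\omega_1)$ supported in $\frac14\le\sigma\le2$.*

*Proof.* Let $D=X-s\partial_s$. From $\operatorname{Ad}(u_{-s})X=X+sU$ we get
$$D(F\circ h_s)=(XF)\circ h_s,\qquad D(S_sF)=S_s(XF-F).$$
Thus $D\sigma=-\sigma$, $D\omega_j=\omega_{j+1}-\omega_j$, and $Dy=-(y-\omega_1)$. The formal adjoint of $D$ is $1-D$.

Choose $\zeta\in C_c^\infty(\frac12,\frac32)$ equal to $1$ near $1$, and put
$$\varphi(y)=\zeta(y)\mathbf 1_{y>1}\frac{(y-1)^{N-1}}{(N-1)!}.$$
Then $\delta(y-1)=\varphi^{(N)}(y)+\psi(y)$ with $\psi\in C_c^\infty(\frac12,\frac32)$.

Let $P=\chi\cdot F_1\cdot F_2\circ h_s$. Where $\chi\neq0$ and $y\ge\frac12$, we have $y-\omega_1\ge\frac38$. Since $\varphi'(y)=-(y-\omega_1)^{-1}D[\varphi(y)]$, integrating by parts $N$ times gives
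$$\iint P\,\varphi^{(N)}(y)=\iint\varphi(y)\,\Big[(D-1)\circ\frac1{y-\omega_1}\Big]^NP.$$
To justify this, first mollify $\varphi$ and then pass to the limit. All terms are integrable by Lemma 1. Now expand by the Leibniz rule and add the term containing $\psi$. ∎

### A dyadic expansion

Let $L_n=2^{-n}t$. Since $A_L-A_{2L}=\frac12(1-\rho(u_L))A_L$, every $F\in\mathcal A$ satisfies
$$F=A_tF+\sum_{n\ge1}\tfrac12(1-\rho(u_{L_n}))A_{L_n}F\quad\text{in }L^4.$$
Let $\Delta_0$ and $\Delta_0'$ be the identity. For $n\ge1$ put
$$\Delta_nQ=\tfrac12\big[Q(x,s)-Q(h_{-L_n}x,s+L_n)\big],\qquad \Delta'_nQ=\tfrac12\big[Q(x,s)-Q(x,s-L_n)\big].$$
Suppose that $Q$ has bounded support in $s$ and that $\sup_s\|Q(\cdot,s)\|_2<\infty$. A change of variables gives
$$\langle Q;F_1,F_2\rangle=\sum_{n,n'\ge0}\langle\Delta_n\Delta'_{n'}Q;A_{L_n}F_1,A_{L_{n'}}F_2\rangle.\tag{3.3}$$
The two shifts commute. By additivity of ergodic integrals, the four resulting values of $(\sigma,\omega)$ are the vertices of a parallelogram with sides
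$$2^{-n}\big(1,\,A_{L_n}\mathbf w(h_{-L_n}x)\big),\qquad -2^{-n'}\big(1,\,A_{L_{n'}}\mathbf w(h_{s-L_{n'}}x)\big).\tag{3.4}$$

### Proof of Theorem A

For $0<\gamma<1$ consider the following property, which does not involve $\tau$:
$$\|A_LF\|_2\lesssim_F L^{-\gamma/2}\qquad\text{for all }F\in\mathcal A_0,\ L>0.\tag{$\mathrm V_\gamma$}$$

*Step 1. If some generator $\tau$ satisfies $C^\tau_{f,f}(t)=O(t^{-\gamma})$ for all $f\in\mathcal A$, then $(\mathrm V_\gamma)$ holds.*

Take $f=F/\tau$. Expanding the square gives $\|\int_0^Lf\circ h_r^\tau\,dr\|_2\lesssim L^{1-\gamma/2}$. Also
$$S_LF(x)=\int_0^{S_L\tau(x)}f(h^\tau_rx)\,dr,\qquad S_L\tau\lesssim L.$$
Apply Lemma 2 to the flow $h^\tau$.

*Step 2. If $(\mathrm V_\gamma)$ holds and $\tau$ is admissible, then $\mu(E_t)\lesssim t^{-\gamma}$ and $|C^\chi(t)|\lesssim t^{-\gamma}$.*

The first bound follows from Lemma 2 and Chebyshev's inequality.

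For the second, take $N=1$, so that $\mathbf w$ is bounded. By the Cauchy–Schwarz inequality, $|\langle Q;F_1,F_2\rangle|\le\|Q\|_*\|F_1\|_2\|F_2\|_2$, where
$$\|Q\|_*=\sup_x\frac1t\int|Q(x,s)|\,ds+\sup_x\frac1t\int|Q(h_{-s}x,s)|\,ds.$$
This norm is invariant under both shifts.

Let $Q=\Phi_{ij}=\Phi'+\mathbf 1_{y>1}\Phi''$, so that $\|Q\|_*\lesssim1$. By (3.4), either shift by $L_n$ changes $\Phi'$ and $\Phi''$ by $O(2^{-n})$. It changes $\mathbf 1_{y>1}$ only where $|y-1|\lesssim2^{-n}$. This condition confines $s$ to an interval of length $O(2^{-n}t)$, whether we fix $x$ or $h_sx$. Hence
$$\|\Delta_n\Delta'_{n'}Q\|_*\lesssim2^{-\max(n,n')}\le2^{-(n+n')/2}.$$
Now (3.2), (3.3) and $(\mathrm V_\gamma)$ give
$$|C^\chi(t)|\lesssim t^{-\gamma}\sum_{n,n'}2^{-(n+n')(1-\gamma)/2}\lesssim t^{-\gamma}.$$

*Conclusion.* If $\beta<1$, Step 1 with $\tau=1$ gives $(\mathrm V_\beta)$. Then Step 2 and (3.1) prove part 1. The same steps show that for every admissible $\tau$, including $\tau=1$,
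$$\min(\alpha(\tau),1)=\sup\{\gamma<1:(\mathrm V_\gamma)\text{ holds}\}.$$
This proves part 2. ∎

## 4. A decoupling lemma

We use [BD, Theorem 1.2] in the following standard form.

**Cone decoupling.** *Let $2\le p\le6$, $C\ge1$ and $H\in\mathbb N$. For $0\le\nu<H$, let $g_\nu$ be a function on $\mathbb R^3$ with Fourier support in the $CH^{-2}$-neighbourhood of*
$$\{a(1,z,z^2):\ C^{-1}\le|a|\le C,\ \nu/H\le z\le(\nu+1)/H\}.$$
*Then $\|\sum g_\nu\|_p\lesssim_{\varepsilon,C}H^\varepsilon\big(\sum\|g_\nu\|_p^2\big)^{1/2}$.*

By Fubini's theorem and Minkowski's inequality, the same bound holds in any dimension if a surjective linear map sends the Fourier supports into these sets. The constant does not depend on that map.

Decompose $\mathfrak g$ into irreducible $\mathfrak{sl}_2$-modules of dimensions $m_i+1$, with lowest weight vectors $Z_i$. These dimensions are the sizes of the Jordan blocks of $\operatorname{ad}U$. Let $m=\max m_i$. For $\xi\in\mathfrak g^*$ put
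$$q_i(z)=\xi(\operatorname{Ad}(u_z)Z_i).$$
This identifies $\mathfrak g^*$ with the space of tuples of real polynomials with $\deg q_i\le m_i$.

Divide $[0,1]$ into $K$ equal intervals $I$, with left endpoints $s_I$. Let $\Omega_I$ be the set of $\xi$ with $\frac12\le|\xi|\le2$ for which some $s\in I$ satisfies
$$|q_i^{(j)}(s)|\le K^{-m-1}\qquad\text{for all }i\text{ and all integers }0\le j\le m_i/2.$$

**Lemma 4.** *Let $2\le p\le6$ and $\varepsilon>0$. There is $n$ with the following property. If $K=H^n$ with $H\in\mathbb N$, and each $f_I\in L^2(\mathfrak g)$ has Fourier support in $\Omega_I$, then*
$$\Big\|\sum_If_I\Big\|_p\lesssim K^{1-\theta_p+\varepsilon}\Big(\frac1K\sum_I\|f_I\|_p^p\Big)^{1/p}.$$

*Proof.* We may assume that $H$ is large. After a fixed smooth partition of unity in $\xi$, we may assume that one component $q=q_i$ has norm $\gtrsim1$ on all the Fourier supports. Put $d=m_i$. If $d=0$, the supports are empty.

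*The case $d=1$.* Here $\theta_p=1/p$. On the Fourier support of $f_I$ we have $|q'|\asymp1$ and $|q(s_I)|\lesssim1/K$. So $f_I=T_If_I$, where $T_I$ has multiplier $\eta_1(q')\eta_2(Kq(s_I))$ for fixed $\eta_1\in C_c^\infty(\mathbb R\setminus\{0\})$ and $\eta_2\in C_c^\infty(\mathbb R)$.

These multipliers have boundedly overlapping supports, and their kernels are measures of bounded mass. So the map $(g_I)\mapsto\sum T_Ig_I$ has norm $O(1)$ from $\ell^2L^2$ to $L^2$, and norm $O(K)$ from $\ell^\infty L^\infty$ to $L^\infty$. By interpolation its norm from $\ell^pL^p$ to $L^p$ is $O(K^{1-2/p})$, as required.

*The case $d\ge2$.* Put $c_j=q^{(j)}(s_I)/j!$. Using smooth dyadic cutoffs in these linear functionals, split $f_I$ into $O((\log K)^{d+1})$ pieces, indexed by tuples $(\lambda_0,\dots,\lambda_d)$ of dyadic numbers, on which
$$\max(|c_j|,K^{-m-1})\asymp\lambda_j.$$
The cutoffs are uniformly bounded on $L^p$. It therefore suffices to treat a single tuple, the same for all $I$.

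At some $s\in I$, both $|q(s)|$ and $|q'(s)|$ are at most $K^{-m-1}$. By Taylor's formula,
$$\lambda_1\lesssim K^{-m-1}+\max_{j\ge2}\lambda_jK^{1-j},\qquad \lambda_0\lesssim K^{-m-1}+\max_{j\ge2}\lambda_jK^{-j}.$$
Since $q$ has norm $\asymp1$, it follows that $\max_{j\ge2}\lambda_j\gtrsim1$. Consequently, for $1/K\le h\le1$,
$$K^{-m}+\lambda_0+\lambda_1h\lesssim\max_{j\ge2}\lambda_jh^j.\tag{4.1}$$

Call a scale $h=H^{-\nu}$, $0\le\nu<n$, *good* if the numbers $\lambda_jh^j$, $0\le j\le d$, have pairwise ratios outside $[H^{-2},H^2]$. Each pair of indices excludes at most five scales. So at most $5(d+1)^2$ scales are not good.

Let $h$ be good, and let $j$ maximize $\lambda_jh^j$. By (4.1), $j\ge2$ and $\lambda_j\gtrsim K^{-m}$, so $|c_j|\asymp\lambda_j$. Let $J=[s_J,s_J+h]$ be an interval of the partition of $[0,1]$ at scale $h$. For $I\subset J$ put $z_I=(s_I-s_J)/h$. On the Fourier support of $f_I$ we have, coefficient by coefficient,
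$$\frac{q(s_J+hz)}{\lambda_jh^j}=a(z-z_I)^j+O(H^{-2}),\qquad|a|\asymp1.$$
Take the coefficients of $z^j,z^{j-1},z^{j-2}$ and divide them by $1,-j,\binom j2$. This defines a surjective linear map to $\mathbb R^3$, the same for all $I\subset J$, with values $a(1,z_I,z_I^2)+O(H^{-2})$.

Write $f_J=\sum_{I\subset J}f_I$. Cone decoupling gives, for any $\varepsilon'>0$,
$$\|f_J\|_p\lesssim H^{\varepsilon'}\Big(\sum_{J'\subset J,\ |J'|=h/H}\|f_{J'}\|_p^2\Big)^{1/2}.$$
At the remaining scales the same inequality holds trivially with the factor $H^{1/2}$. Iterating over all $n$ scales,
$$\Big\|\sum f_I\Big\|_p\lesssim K^{\varepsilon'+5(d+1)^2/(2n)}\Big(\sum\|f_I\|_p^2\Big)^{1/2}.$$
Take $\varepsilon'$ small and $n$ large. The lemma follows from Hölder's inequality and $\theta_p\le\frac12$. ∎

## 5. Proof of Theorem C

Put $e(\ell)=\|A_\ell f\|_p$, and fix $0<\gamma<\min(\theta_p,b_p)$. Choose $0<\varepsilon<\theta_p-\gamma$, and take $n$ from Lemma 4. For large $\ell$ put
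$$K=\lfloor\ell^\eta\rfloor^n,\qquad R=K^{m+2},$$
where $\eta>0$ is a small constant chosen below. Define
$$v_s=\rho(u_sa_\ell)f,\qquad v_I=\int_Iv_s\,ds,\qquad v=\sum_Iv_I=\rho(a_\ell)A_\ell f.$$
Then $\|v_I\|_p=K^{-1}e(\ell/K)$ and $\|v\|_p=e(\ell)\le e(\ell/K)$.

Let $\vartheta_0$ be an even Schwartz function on $\mathfrak g$ whose Fourier transform equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Define $\vartheta$ by $\hat\vartheta(\xi)=\hat\vartheta_0(\xi)-\hat\vartheta_0(2\xi)$. Put
$$\Pi^0_\Lambda=\int\vartheta_0(Z)\rho(\exp(Z/\Lambda))\,dZ,\qquad \Pi_\Lambda=\Pi^0_\Lambda-\Pi^0_{\Lambda/2}=\int\vartheta(Z)\rho(\exp(Z/\Lambda))\,dZ.$$
Since $\|v\|_{p,1}\lesssim\ell^m$, we have $\|v-\Pi^0_\Lambda v\|_p\lesssim\ell^m/\Lambda$. Hence
$$e(\ell)\le\|\Pi^0_{R^2}v\|_p+\sum_\Lambda\|\Pi_\Lambda v\|_p+O(\ell^{-1}),\tag{5.1}$$
where the sum is over $O(\log\ell)$ values $\Lambda\ge R^2$.

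### Low frequencies

Up to an operator of norm $O(K^{-N})$ for every $N$, the operator $\Pi^0_{R^2}$ equals $\rho(\psi)=\int_G\psi(g)\rho(g)\,dg$. Here $\psi$ is smooth and supported in a fixed compact set, $\|\psi\|_1\lesssim1$, and each derivative of $\psi$ is bounded by a power of $K$.

Apply (2.1) to $f$ and $\rho(u_{-s})\rho(\psi)^*g$, for arbitrary $g\in L^2$. This gives $\|\rho(\psi)v\|_2\lesssim K^C\ell^{-\beta/2}$ for a constant $C$ independent of $\eta$. The same argument applies to the derivatives of $\rho(\psi)v$, since they only differentiate $\psi$.

If $M$ is compact, Sobolev embedding gives a bound of the same form in $L^p$. Otherwise we interpolate with $\|\rho(\psi)v\|_q\lesssim1$ for large $q$, and obtain $K^C\ell^{-\gamma'}$ for any $\gamma'<\beta/p$. In both cases, if $\eta$ is small enough,
$$\|\Pi^0_{R^2}v\|_p\lesssim\ell^{-\gamma}.\tag{5.2}$$

### High frequencies

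We claim that for $\Lambda\ge R^2$ and every $N$,
$$\|\Pi_\Lambda v\|_p\lesssim K^{-\theta_p+\varepsilon}e(\ell/K)+K^{-N}.\tag{5.3}$$
Take $\chi_1\in C_c^\infty(\mathfrak g)$ equal to $1$ for $|Z|\le2$. For $x\in M$ put
$$F_{x,I}(Z)=\chi_1(Z/R)\,v_I(x\exp(Z/\Lambda)),\qquad F_x=\sum_IF_{x,I}.$$

*(a) Fourier support.* Suppose that $\frac12\le|\xi|\le2$ and $\xi\notin\Omega_I$. For each $s\in I$ there is a vector
$$P=\operatorname{Ad}(u_s)(\operatorname{ad}U)^jZ_i,\qquad j\le m_i/2,$$
with $|\xi(P)|>K^{-m-1}$. The weight of $(\operatorname{ad}U)^jZ_i$ is $j-m_i/2\le0$. Therefore $\|P^kv_s\|_p\lesssim_k1$, uniformly in $\ell$.

Use the coordinates $Z'=Z/R$, which range over a bounded set. In them, the left-invariant field $(R/\Lambda)P$ becomes $\tilde P=\mathbf p(RZ'/\Lambda)\cdot\nabla$, where $\mathbf p$ is smooth and $\mathbf p(0)=P$. The derivative of the phase $R\xi(Z')$ along $\tilde P$ is
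$$R\,\xi(\mathbf p(RZ'/\Lambda))=R\,\xi(P)+O(1).$$
For large $K$ its modulus is at least $K/2$. All its derivatives are $O(1)$, because $\Lambda\ge R^2$. Each integration by parts along $\tilde P$ therefore gains a factor $K^{-1}$, and it differentiates $v_s$ only along $P$. After integrating over $s\in I$, we obtain
$$\|\hat F_{x,I}(\xi)\|_{L^p(d\mu(x))}\lesssim K^{-N}\quad\text{for every }N.$$

*(b) Decoupling.* Let $f_{x,I}$ have Fourier transform $\mathbf 1_{\Omega_I}\hat\vartheta\hat F_{x,I}$. By (a) and the Hausdorff–Young and Hölder inequalities, $f_{x,I}$ differs from $\vartheta*F_{x,I}$ by $O(K^{-N})$ in $L^p(M\times\mathfrak g)$. By invariance of $\mu$,
$$\|\vartheta*F_{x,I}\|_{L^p(M\times\mathfrak g)}\lesssim R^{\dim G/p}\|v_I\|_p.$$
Apply Lemma 4 for each $x$, and integrate the $p$-th powers over $M$:
$$\|\vartheta*F_x\|_{L^p(M\times\mathfrak g)}\lesssim R^{\dim G/p}K^{-\theta_p+\varepsilon}e(\ell/K)+K^{-N}.\tag{5.4}$$

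*(c) Return to $M$.* Fix $|W|\le R$. For $|Z|\le R$ define $\Theta(Z)$ by
$$\exp((W+Z)/\Lambda)=\exp(W/\Lambda)\exp(\Theta(Z)/\Lambda).$$
Then $\Theta(0)=0$ and $d\Theta=\mathrm{id}+O(R/\Lambda)=\mathrm{id}+O(1/R)$. Since $\vartheta$ is Schwartz, the image under $\Theta$ of the measure $\vartheta\mathbf 1_{|Z|\le R}\,dZ$ differs from $\vartheta\,dZ$ by $O(1/R)$ in total variation. Thus
$$\big\|(\vartheta*F_x)(W)-(\Pi_\Lambda v)(x\exp(W/\Lambda))\big\|_{L^p(d\mu(x))}\lesssim R^{-1}\|v\|_p\le K^{-1}e(\ell/K).$$
Taking the $L^p$ average over $|W|\le R$ and using (5.4) proves (5.3).

### Conclusion

By (5.1)–(5.3) with $N$ large,
$$e(\ell)\lesssim(\log\ell)K^{-\theta_p+\varepsilon}e(\ell/K)+\ell^{-\gamma}.$$
So for all large $\ell$,
$$\ell^\gamma e(\ell)\le\tfrac12(\ell/K)^\gamma e(\ell/K)+O(1).$$
Since $e$ is bounded, $\ell^\gamma e(\ell)$ is bounded. ∎

## 6. Triple correlations when $\kappa=2$

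In this section $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. The subalgebra $\mathfrak g_1$ is abelian and contains $U$. For $\phi\in C_c^\infty(\mathfrak g_1)$ and $L>0$ put
$$B_L^\phi=\int_{\mathfrak g_1}\phi(Y)\rho(\exp LY)\,dY,\qquad\text{so that}\quad\rho(a_L)B^\phi_{L'}=B^\phi_{L'/L}\,\rho(a_L).$$
We need the following commutation rule.

> $(*)$ For $Z\in\mathfrak g_j$, the operator $L^jZB_L^\phi$ is a finite sum of operators $B_L^{\phi'}$ and $B_L^{\phi'}L^{j'}Z'$, where $Z'\in\mathfrak g_{j'}$ and $j\le j'\le0$. The functions $\phi'$ and the vectors $Z'$ do not depend on $L$.

To prove it, expand $Z\rho(\exp LY)=\rho(\exp LY)e^{-L\operatorname{ad}Y}Z$, and integrate the $\mathfrak g_1$-component by parts in $Y$.

By $(*)$, we have $\|\rho(a_L)B_L^\phi f\|_{p,k}\lesssim\|f\|_{p,k}$ for $L\ge1$.

**Lemma 5.** *For all $\phi$, $k$ and $\varepsilon>0$ there is $k'$ such that, for $L\ge1$ and $f\in H^\infty$ of mean zero,*
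$$\|\rho(a_L)B_L^\phi f\|_{2,k}\lesssim L^{-\beta/2+\varepsilon}\|f\|_{2,k'}.$$

*Proof.* Suppose the statement holds for all $\phi$ and $k$ with the factor $L^{-c}$. This is true for $c=0$. By (2.1),
$$\|B_L^\phi f\|_2^2=\big\langle\rho(a_L)f,\ (B_1^\phi)^*\rho(a_L)B_L^\phi f\big\rangle\lesssim L^{-\beta/2-c}\|f\|_{2,k'}^2.$$
So the statement holds with $c$ replaced by $\frac12(\frac\beta2+c)$, first for $k=0$ and then for all $k$ by $(*)$. Under iteration, $c$ tends to $\beta/2$. ∎

**Proposition 6.** *Let $f_1,f_2,f_3\in\mathcal A_0$ and $\varepsilon>0$. For $s\ge1$ and $0\le r\le s$,*
$$\Big|\int f_1\cdot f_2\circ h_r\cdot f_3\circ h_s\,d\mu\Big|\lesssim s^{-\beta+\varepsilon}\big(1+\min(r,s-r)\big)^{\beta-b}.$$

*Proof.* Assume that $s$ is large, and denote the integral by $\mathcal T(f_1,f_2,f_3)$. Put $(z_1,z_2,z_3)=(0,r,s)$, and let $d_i=\min_{j\ne i}|z_i-z_j|$.

Call a family of functions *tame* if every fixed word in elements of $\mathfrak g_1$, $\mathfrak g_0$ and $s^{-1}\mathfrak g_{-1}$ maps it to a family bounded in each $L^p$, $p<\infty$. The functions $f_i$ are tame. The operators $B_L^\phi$ commute with $\mathfrak g_1$. So by $(*)$ they preserve tameness, uniformly for $0<L\le s$.

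*Step 1. For tame arguments and fixed $Y_1,\dots,Y_N\in\mathfrak g_1$, applying $(d_iY_1)\cdots(d_iY_N)$ to the $i$-th argument leaves $\mathcal T$ bounded.*

We may assume $d_i>0$. Let $P$ be the multiple of $\prod_{j\ne i}(z-z_j)$ with $P(z_i)=d_i$. Since $\prod_{j\ne i}|z_i-z_j|\ge d_is/2$, we have $|P'|\lesssim1$ on $[0,s]$ and $|P''|\lesssim1/s$.

Choose $Y'\in\mathfrak g_0$ and $Y''\in\mathfrak g_{-1}$ with $-[U,Y']=Y_1$ and $-[U,Y'']=Y'$. There is $Z\in\mathfrak g$ such that
$$\operatorname{Ad}(u_{-z})Z=P(z)Y_1+P'(z)Y'+P''Y''\qquad\text{for all }z,$$
because the right side solves the same linear differential equation as the left.

The $Z$-derivative of the integrand of $\mathcal T$ has integral zero. So applying $d_iY_1$ to the $i$-th argument gives minus the sum over $j$ of the terms in which $P'(z_j)Y'+P''Y''$ is applied to the $j$-th argument.

For $j\ne i$ this operator preserves tameness. For $j=i$, commute it to the right of the remaining factors, using
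$$[Y',d_iY]=d_i[Y',Y],\qquad[s^{-1}Y'',d_iY]=(d_i/s)[Y'',Y]\qquad(Y\in\mathfrak g_1),$$
where $[Y',Y]\in\mathfrak g_1$ and $[Y'',Y]\in\mathfrak g_0$. We obtain a bounded combination of expressions of the original form with at most $N-1$ factors. Step 1 follows by induction on $N$.

*Step 2. Inserting averages.* Fix a small $\eta>0$, and let $L=d_is^{-\eta}$. Take $\phi_0$ with integral $1$. In a basis $(Y_a)$ of $\mathfrak g_1$ with coordinates $(y_a)$,
$$1-B_L^{\phi_0}=-s^{-\eta}\sum_a(d_iY_a)\int_0^1B_{uL}^{y_a\phi_0}\,du.$$
By Step 1, applying $(1-B_L^{\phi_0})^N$ to the $i$-th argument makes $\mathcal T$ of size $O(s^{-N\eta})$. Also $1-(1-B_L^{\phi_0})^N=B_L^\phi$, where $\phi$ is a combination of convolution powers of $\phi_0$. So we may apply $B_L:=B_L^\phi$ to the $i$-th argument at a cost of $O(s^{-N\eta})$. We take $N\eta>b$.

*Step 3. The estimate.* Suppose $r\le s/2$. The other case is the same with the indices $1$ and $3$ exchanged. Put
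$$L=\max(1,rs^{-\eta}),\qquad L'=(s-r)s^{-\eta}\ge L.$$
By Step 2 we may replace $f_3$ by $B_{L'}B_{L'}f_3$. If $L>1$, we may also replace $f_1,f_2$ by $B_Lf_1,B_Lf_2$. If $L=1$, read $B_L$ below as the identity.

Let $W=B_Lf_1\cdot\rho(u_r)B_Lf_2$. Since $\mu(f_3)=0$ and $B_{L'}$ commutes with $\rho(u_s)$,
$$|\mathcal T|\le\|B_{L'}^*(W-\mu(W))\|_2\,\|B_{L'}f_3\|_2+O(s^{-b}).$$
We have
$$\rho(a_L)W=\rho(a_L)B_Lf_1\cdot\rho(u_{r/L})\rho(a_L)B_Lf_2,\qquad r/L\le s^\eta.$$
Lemma 5 gives $\|\rho(a_L)B_Lf_i\|_{4,k}\lesssim L^{-b_4+\varepsilon}$. Here we use Sobolev embedding if $M$ is compact, and interpolation with large $L^q$ norms otherwise. Since $2b_4=b-\beta/2$ in both cases,
$$\|\rho(a_L)W\|_{2,k}\lesssim s^{2k\eta}L^{\beta/2-b+2\varepsilon}.$$
Apply Lemma 5 to $\rho(a_L)W-\mu(W)$ at scale $L'/L$, and to $f_3$ at scale $L'$. For some $k$ independent of $\eta$,
$$|\mathcal T|\lesssim(L'/L)^{-\beta/2+\varepsilon}\cdot s^{2k\eta}L^{\beta/2-b+2\varepsilon}\cdot L'^{-\beta/2+\varepsilon}+s^{-b}.$$
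(The order $k'$ in the proof of Lemma 5 does not depend on $\phi$.) Choose $\eta$ small in terms of $k$ and $\varepsilon$, and rename $\varepsilon$. ∎

## 7. Proofs of Theorem B and the Corollary

### Proof of Theorem B

Use the notation of §3 with $N=6$. For small $\varepsilon>0$ put $\gamma_p=\min(\theta_p,b_p)-\varepsilon\in(0,\frac12)$. From the definitions,
$$4\gamma_4\ge\min(b,\kappa)-4\varepsilon,\qquad\text{and}\qquad3\gamma_3=\min(b,\kappa)-3\varepsilon\ \text{ if }\kappa\le\tfrac32.\tag{7.1}$$
By Theorem C, $\|A_LF\|_p\lesssim L^{-\gamma_p}$ for $F\in\mathcal A_0$, $p\in\{3,4\}$ and all $L>0$.

*Cutoffs.* Lemma 2 and Chebyshev's inequality give $\mu(E_t)\lesssim t^{-4\gamma_4}$. By (3.1) and (7.1), we may replace $C^\tau_{f,g}$ by $C^\chi$.

For $|s|\le2t$, the set $\{x:|\omega|\ge1\}$ also has measure $O(t^{-4\gamma_4})$, and $\omega$ is bounded in every $L^q$, $q<\infty$. So by Hölder's inequality we may multiply each $\Phi_{ij}$ in (3.2) by a smooth compactly supported function of $\omega$ equal to $1$ on the unit ball. Each resulting function $\Phi$ lies in $C_c^4$. Write
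$$\Phi(\sigma,\omega)=\Phi(\sigma,0)+\partial_\omega\Phi(\sigma,0)\cdot\omega+\Psi(\sigma,\omega).$$

*The constant term.* The functions $\Phi_{ij}$ do not depend on $\tau$. For $\tau=1$ we have $\omega=0$ and $\chi=1$. So (3.2), applied to the homogeneous flow and the same $F_1,F_2$, shows that the terms $\Phi_{ij}(\sigma,0)$ contribute exactly $C_{F_2,F_1}(t)=C_{\tilde f,\tilde g}(t)$.

*The remainder.* We have
$$|\partial_\sigma^i\partial_\omega^c\Psi|\lesssim|\omega|^{2-|c|}\qquad(i+|c|\le2).$$
Let $a$ and $a'$ be the moduli of the two averages of $\mathbf w$ in (3.4). Let $\varrho$ be the largest value of $|\omega|$ at the vertices of the parallelogram, omitting the corresponding shift if $n=0$ or $n'=0$. Then
$$|\Delta_n\Delta'_{n'}\Psi|\lesssim2^{-n-n'}(\varrho+a)(\varrho+a')\,\mathbf 1_{|s|\le3t}.$$
For each $|s|\le3t$, we have $\|\varrho+a\|_p\lesssim L_n^{-\gamma_p}$ and $\|\varrho+a'\|_p\lesssim L_{n'}^{-\gamma_p}$. Apply (3.3) and Hölder's inequality with four $L^4$ norms. The contribution of $\Psi$ is
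$$\lesssim\sum_{n,n'}2^{-n-n'}(L_nL_{n'})^{-2\gamma_4}\lesssim t^{-4\gamma_4}.$$

*The linear term.* For $Q=\partial_\omega\Phi(\sigma,0)\cdot\omega$ we have in the same way
$$|\Delta_n\Delta'_{n'}Q|\lesssim2^{-n-n'}(\varrho+a+a')\,\mathbf 1_{|s|\le3t}.$$
Hölder's inequality with three $L^3$ norms bounds its contribution by $O(t^{-3\gamma_3})$. By (7.1), this suffices if $\kappa\le\frac32$.

If $\kappa=2$, we write out $\omega$ instead. The contribution is a finite sum of terms
$$\frac1{t^2}\int_{t/4}^{2t}c(s/t)\int_0^s\Big(\int f_1\cdot f_2\circ h_r\cdot f_3\circ h_s\,d\mu\Big)dr\,ds,$$
with $c$ bounded and $f_i\in\mathcal A_0$. By Proposition 6, each is $O(t^{-\min(b,\beta+1)+2\varepsilon})$. Finally $\min(b,\beta+1)\ge\min(b,2)$, because $b\le3\beta/2$.

Since $\varepsilon$ is arbitrary, Theorem B follows. ∎

### Proof of the Corollary

Part 1 follows from Theorem B and $(\mathrm M_\beta)$.

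For part 2, let $M$ be compact. The Banach–Steinhaus theorem on the Fréchet space $C^\infty(M)$ gives $(\mathrm M_\beta)$ for every $0<\beta<\alpha(1)$. Hence $\alpha(\tau)\ge\min(\alpha(1),\kappa)$. If $\alpha(1)<\kappa$, choose such a $\beta$ with $3\beta/2>\alpha(1)$. The error in Theorem B then has exponent strictly greater than $\alpha(1)$. The map $f\mapsto\tilde f$ is onto $\mathcal A_0$, so $\alpha(\tau)=\alpha(1)$.

For part 3, differentiating $\delta(S_s\tau-t)$ gives
$$t^j\frac{d^j}{dt^j}C^\tau_{f,g}(t)=(-1)^j\langle\delta^{(j)}(y-1);F_1,F_2\rangle.$$
The horocycle flow on a compact quotient is uniquely ergodic, by Furstenberg's theorem. So for large $t$ we have $\chi=1$ wherever $\frac12\le y\le\frac32$, and inserting $\chi$ changes nothing. Write $\delta^{(j)}(y-1)=\varphi^{(6+j)}+\psi^{(j)}$ and integrate by parts $6+j$ times, as in Lemma 3. This gives an identity of the form (3.2), with $C^4$ kernels independent of $\tau$. The rest of the proof of Theorem B is unchanged. ∎

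**Coboundaries.** The correlation of the coboundary $\tau^{-1}Uf$ with $g$ is $\frac d{dt}C^\tau_{f,g}$. For the homogeneous flow,
$$t\,\frac d{dt}C_{\tilde f,\tilde g}=-C_{X\tilde f,\tilde g}-C_{\tilde f,X\tilde g}.$$
So on a compact quotient of $\mathrm{SL}_2(\mathbb R)$, part 3 shows that correlations of smooth coboundaries satisfy Ratner's bound [Rat] multiplied by $t^{-1}$. This is the rate conjectured in the footnote on Theorem 4 of [R2].
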